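# Split-Generation of the Fukaya Category via Spectral Invariants

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be an oriented, spin, monotone Lagrangian in a closed simply connected symplectic manifold $X$. We compute, in Floer-theoretic terms, the ideal of classes in $\mathrm{QH}^*(X)$ whose spectral invariants are unbounded above on Hamiltonians vanishing on $L$. If $\pi_1(L)$ is finite or $L$ is a torus, this ideal is the kernel of the closed-open map to Hochschild cohomology. We deduce converses to two basic implications from Lagrangian Floer theory to the rigidity theory of Entov and Polterovich. First, $L$ is heavy if and only if its Floer cohomology with coefficients in $\mathbf k[\pi_1(L)]$ is non-zero. Second, a simply connected Lagrangian or a torus satisfies Abouzaid's generation criterion if and only if it is superheavy, and if and only if it meets every heavy set.

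## 1 Introduction

### 1.1 Generators and rigid sets

Let $(X,\omega)$ be a closed simply connected symplectic $2n$-manifold with $[\omega]=c_1(X)$, and let $\mathbf k$ be an algebraically closed field. Let $L\subset X$ be a closed, connected, oriented, monotone Lagrangian, with a spin structure unless $\operatorname{char}\mathbf k=2$. Throughout, $e$ is a non-zero even idempotent in $\mathrm{QH}^*(X)$.

Each irreducible finite-rank local system on $L$ defines an object in one of the monotone Fukaya categories $\mathcal F(X)_\lambda$. These objects form full subcategories $\mathcal L_\lambda$, and there is a closed-open map
$$\mathcal{CO}_L\colon \mathrm{QH}^*(X)\to\prod_{\lambda\in\mathbf k}\mathrm{HH}^*(\mathcal L_\lambda).$$
The generation criterion of Abouzaid and Sheridan says that if $\mathcal{CO}_L$ is injective on $e\,\mathrm{QH}^*(X)$, then $\mathcal L_\lambda$ split-generates the $e$-summand of $\mathcal F(X)_\lambda$ for every $\lambda$. See [Ab1, Sh], [Sm1, Appendix A], and [Ko] for local systems of higher rank.

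Hamiltonian dynamics gives another way to measure how much of $X$ is controlled by $L$. Let $c(a,H)$ be the cohomological spectral invariant of a class $a$ and a function $H$, and let $\zeta_e(H)=\lim_{s\to\infty}c(e,sH)/s$. Following Entov–Polterovich [EP2], with the signs of [MSV], a compact set $A\subset X$ is

- *$e$-heavy* if $\zeta_e(H)\le\max_AH$ for all $H$;
- *$e$-superheavy* if $\zeta_e(H)\ge\min_AH$ for all $H$.

We omit $e$ when it is the unit. Heavy sets are non-displaceable, and an $e$-superheavy set meets every $e$-heavy set.

Information is known to pass from the first theory to the second. A Lagrangian with non-zero Floer cohomology is heavy [Al, EP2, FOOO]. One that satisfies the generation criterion meets every heavy set, by an argument of Deshmukh reported in [MSV]; see [ABC, AFOOO] for other quantitative uses of the criterion. The purpose of this paper is to reverse both implications.

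### 1.2 Floer cohomology with coefficients

Our starting point is the work of Smith [Sm1], who studies $\mathcal{CO}_L$ through Floer cohomology with coefficients in $\mathbf k[\mathrm H_1(L;\mathbb Z)]$. We need the version over $S=\mathbf k[\pi_1(L)]$.

The count of Maslov index $2$ discs is a central element $W_L\in S$. An $S$-bimodule $E$ is the same as a local system on $L\times L$, and we call it *unobstructed* if the left and right actions of $W_L$ agree. In this case there is a self-Floer cohomology group $\mathrm{HF}^*(L;E)$, in which the two boundary arcs of a strip act on the two sides of $E$. For $E=S$ it is a ring, and it receives a unital homomorphism
$$\mathcal{CO}^0_{\mathbf L}\colon\mathrm{QH}^*(X)\to\mathrm{HF}^*(L;S).$$
When $\pi_1(L)$ is abelian these are the ring and the map of [Sm1].

### 1.3 The motivating example

Let $X$ be toric and let $L$ be its monotone fibre. Entov–Polterovich [EP2] showed that $L$ is superheavy by estimating actions and indices of periodic orbits. Evans–Lekili [EL] and Smith [Sm1] showed that $L$ split-generates, and both proofs use the classification of discs on $L$. Our results show that the first theorem implies the second, for reasons unrelated to toric geometry.

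### 1.4 Main results

For a compact set $A\subset X$, let $I_A\subset\mathrm{QH}^*(X)$ be the ideal spanned by the homogeneous classes $a$ with
$$\sup\{c(a,H): H|_A\le0\}=+\infty.$$
Let $\Delta\subset X^-\times X$ be the diagonal. Its endomorphism ring is $\mathrm{QH}^*(X)$, so $e$ cuts out a summand $\Delta_e$.

**Theorem A** (Section 3).

1. *A class lies in $I_L$ if and only if it annihilates $\operatorname{Hom}^*(\Delta,T)$ for every twisted complex $T$ of unobstructed local systems, of any rank, on $L\times L$. In particular, $eI_L=0$ if and only if these local systems split-generate $\Delta_e$.*
2. *If $\pi_1(L)$ is finite or $L$ is a torus, then $I_L=\ker\mathcal{CO}_L$.*

The first consequence characterises heavy Lagrangians, with no further hypothesis on their topology.

**Theorem B** (Section 4). *The Lagrangian $L$ is $e$-heavy if and only if $\mathcal{CO}^0_{\mathbf L}(e)\neq0$. If $\pi_1(L)$ is virtually abelian, this holds if and only if $e\cdot\mathrm{HF}^*((L,V),(L,V))\ne0$ for some irreducible local system $V$ of finite rank.*

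The second characterises generators.

**Theorem C** (Section 5). *Suppose that $L$ is simply connected, or is a torus, or admits a metric of positive Ricci curvature. The following are equivalent.*

1. *$\mathcal{CO}_L$ is injective on $e\,\mathrm{QH}^*(X)$.*
2. *There is a constant $C$ such that $c(e,H)\ge\min_LH-C$ for all $H$.*
3. *$L$ is $e$-superheavy.*
4. *$L$ meets every $e$-heavy set.*

So either $L$ split-generates the $e$-summand of the Fukaya category, or there is an $e$-heavy set disjoint from $L$.

**Remark 1.1.** By Mak–Sun–Varolgunes [MSV], condition (4) is equivalent to $L$ being *SH-full*. They suggest that for general compact sets this is weaker than superheaviness, and prove equivalence under hypotheses that include the vanishing of $c_1$ on spheres.

For tori, both rigidity properties can be read off from the superpotential.

**Corollary D** (Section 5.3). *A monotone torus $L$ is heavy if and only if $W_L$ has a critical point in $(\mathbf k^\times)^n$. It is superheavy if and only if $\dim\operatorname{Jac}W_L=\dim\mathrm H^*(X;\mathbf k)$.*

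A *stable stem* is a fibre of a map $X\to\mathbb R^N$ with Poisson commuting components, all of whose other fibres are stably displaceable. Stable stems are superheavy [EP2], so Theorem C gives a way to prove generation by displacing other sets.

**Corollary E.** *If $L$ is as in Theorem C and is a stable stem, then $L$ with its irreducible local systems split-generates the Fukaya category of $X$.*

We now describe the proof of Theorem A. In the cotangent bundle of $L\times L$, the diagonal corresponds to the derived local system with fibre $C_*(\Omega L)$. Its Postnikov truncations are finite twisted complexes of ordinary local systems. The main observation is that monotonicity forces these truncations to lift to the Fukaya category of $X^-\times X$, because every obstruction lies in a group that vanishes for degree reasons. The remainder of the $m$th truncation is highly connected, and we convert this into an action gain of about $m/2$.

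**Remark 1.2.** Loop space coefficients go back to Barraud–Cornea [BaC]. The limit over Hamiltonians that we use is the one defining relative Floer theory [Va, AGV], and the view of that theory as a deformation of a local one appears in [BSV, Su]. For spheres, the tower plays the role of the iterated Dehn twists in Seidel's generation argument [Se].

**Remark 1.3.** The implications (2) $\Rightarrow$ (3) $\Rightarrow$ (4) hold for every $L$. We do not know whether (4) implies (2) without a topological hypothesis.

### 1.5 Structure of the paper

Section 2 collects background on spectral invariants and the diagonal. Section 3 constructs the tower and proves Theorem A, and Section 4 deduces Theorem B. Section 5 proves Theorem C and Corollary D, using a construction of Riemannian metrics in which all long geodesics are unstable.

## 2 Setup

### 2.1 Conventions

Floer complexes are cohomological. Differentials, and continuation maps of increasing homotopies, do not decrease action. In a cotangent bundle, an orbit of $h(|p|)$ at radius $r$ has action $h(r)-rh'(r)$.

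To keep track of actions we unroll the $\mathbb Z/2$-grading and work over $\mathbf k[q^{\pm1}]$, where $q$ has degree $2$ and action $1$. By monotonicity, a chord placed in a given degree then has a well-defined action.

We allow local systems of arbitrary rank on closed Lagrangians [Ab4, Ko]. Index $2$ discs act on a local system $E$ by an endomorphism $\mathfrak m_0(E)$. On morphisms from $E$ to $E'$ the differential squares to
$$x\mapsto\pm q\,\big(\mathfrak m_0(E')\,x-x\,\mathfrak m_0(E)\big).$$
The $A_\infty$-relations with two or more inputs hold as usual, since deleting a disc bubble would leave a moduli space of negative dimension.

### 2.2 Spectral invariants

The number $c(a,H)$ is the largest action of a Floer cocycle representing $a$, with $c(0,H)=+\infty$. It extends to continuous $H$. It is increasing and $C^0$-Lipschitz in $H$, and commutes with adding constants. For commuting $H$ and $H'$ we have
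$$c(ab,H+H')\ge c(a,H)+c(b,H').\tag{2.1}$$
Poincaré duality [EP1, Lemma 2.2] gives
$$c(e,-H)=-\sup\Big\{c(a,H):a\in\mathrm{QH}^{2n}(X),\ \textstyle\int_Xae\neq0\Big\}.\tag{2.2}$$

The functions with $H|_A\le0$ are closed under taking maxima, and $c(a+b,H)\ge\min\{c(a,H),c(b,H)\}$. Together with (2.1), this shows that $I_A$ is an ideal, and that each of its homogeneous elements satisfies the defining condition.

**Lemma 2.1.**

1. *$A$ is $e$-heavy if and only if $e\notin I_A$.*
2. *$eI_A=0$ if and only if there is a constant $C$ with $c(e,H)\ge\min_AH-C$ for all $H$.*

*Proof.* (1) By (2.1) we have $c(e,H)\le\zeta_e(H)$, so heaviness implies $e\notin I_A$. If $A$ is not $e$-heavy, there is an $H$ with $H|_A\le0$ and $\zeta_e(H)>0$. Then $c(e,sH)\to\infty$.

(2) Suppose the bound holds. For non-zero $a\in e\,\mathrm{QH}^*(X)$ and $H|_A\le0$, (2.1) gives
$$c(a,H)\le c(a,0)-c(e,-H)\le c(a,0)+C.$$
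Hence $a\notin I_A$.

Conversely, suppose $eI_A=0$. The subspaces
$$\{b\in e\,\mathrm{QH}^{2n}(X): c(b,H)\ge C\text{ for some }H\text{ with }H|_A\le0\}$$
decrease with $C$ and have zero intersection, so they vanish for some $C$. If $\int_X ae\neq0$ and $H|_A\le 0$, then $c(a,H)+c(e,0)\le c(ae,H)<C$. Now apply (2.2). $\square$

### 2.3 The diagonal

Put $Z=X^-\times X$ and $P=L\times L$, and write $P_E$ for $P$ with a local system $E$. We give $Z$ the usual background class, for which $\Delta$ is an object of $\mathcal F(Z)_0$ with endomorphism ring $\mathrm{QH}^*(X)$. This class is trivial near $P$, since $TX|_L=TL\oplus TL$.

For a function $G$ on $X$, write $(G\oplus G)(x,y)=G(x)+G(y)$. Joining the two components of a strip into a cylinder gives a filtered identification
$$\mathrm{CF}^*(\Delta,\Delta;G\oplus G)=\mathrm{CF}^*(2G),\tag{2.3}$$
compatible with the isomorphisms to $\mathrm{QH}^*(X)$; compare [LZ].

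Joining the components along one edge identifies $\operatorname{Hom}^*(\Delta,P_E)$ with $\mathrm{HF}^*(L;E)$, and $E$ is unobstructed exactly when $\mathfrak m_0(E)=0$. The triangle product and the isomorphism $S\otimes_SE=E$ make $\mathrm{HF}^*(L;E)$ a unital module over $\mathrm{HF}^*(L;S)$. By the usual gluing argument, $\mathrm{QH}^*(X)$ acts through $\mathcal{CO}^0_{\mathbf L}$.

For a twisted complex $T$, let $\operatorname{Ann}(T)\subset\mathrm{QH}^*(X)$ be the annihilator of $\operatorname{Hom}^*(\Delta,T)$. The previous paragraph gives
$$\ker\mathcal{CO}^0_{\mathbf L}=\operatorname{Ann}(P_S)\subset\operatorname{Ann}(P_E)\quad\text{for every unobstructed }E.\tag{2.4}$$

Composition followed by $\int_X$ gives an isomorphism
$$\operatorname{Hom}^*(T,\Delta)\cong\operatorname{Hom}^{2n-*}(\Delta,T)^\vee.\tag{2.5}$$
For $T=P_E$ this is Floer-theoretic Poincaré duality. It holds in any rank, because the two complexes are finite sums of copies of $E^\vee$ and $E$ respectively. The case of twisted complexes follows from the five lemma.

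### 2.4 Hochschild cohomology

**Lemma 2.2.** *If $\pi_1(L)$ is finite, then $\ker\mathcal{CO}_L=\bigcap_T\operatorname{Ann}(T)$, where $T$ runs over twisted complexes of unobstructed finite-rank local systems on $P$.*

*Proof.* Short exact sequences of local systems give exact triangles. The composition factors of an unobstructed finite-rank local system are products $K\times K'$, with $K$ and $K'$ in the same $\mathcal L_\lambda$. Products with different $\lambda$ are orthogonal. So we may fix $\lambda$ and consider twisted complexes $T$ of such products.

Counting quilted strips [Ma, MWW] gives an $A_\infty$-functor $\Phi$ from $\mathcal F(Z)_0$ to $\mathcal L_\lambda$-bimodules, with $\Phi(Y)(K,K')=\mathrm{CF}^*(K\times K',Y)$. It sends products to Yoneda bimodules and $\Delta$ to the diagonal bimodule, and on $\operatorname{Hom}^*(\Delta,\Delta)$ it is the closed-open map. These facts are proved in [Ga1] for exact manifolds, and monotonicity excludes bubbling from the same moduli spaces here.

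By the Yoneda lemma, $\Phi$ is an isomorphism on morphisms out of any such $T$. Hence $a$ acts on $\operatorname{Hom}^*(T,\Delta)=\operatorname{Hom}^*(\Phi T,\Phi\Delta)$ through $\mathcal{CO}_L(a)$. With (2.5), this gives one inclusion.

For the other, note that $\mathcal L_\lambda$ has finitely many objects and finite-dimensional morphism spaces. So each truncation of the bar resolution of $\Phi\Delta$ has the form $\Phi T$. The groups $\operatorname{Hom}^*(\Phi T,\Phi\Delta)$ for these truncations are finite-dimensional, so $\mathrm{HH}^*(\mathcal L_\lambda)$ is their inverse limit. A class annihilating all of them therefore maps to zero in $\mathrm{HH}^*(\mathcal L_\lambda)$. $\square$

## 3 Proof of Theorem A

### 3.1 The local model

Let $N\subset T^*P$ be the conormal bundle of the diagonal of $P=L\times L$, and let $F$ be a cotangent fibre. Let $\mathcal W$ be the $\mathbb Z$-graded wrapped Fukaya category of $T^*P$, enlarged by the objects $P_E$ as in [Ab4].

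By Abouzaid [Ab2, Ab3], the objects $N$ and $P$ are quasi-isomorphic to finite twisted complexes on $F$, and $R=\mathrm{CW}^*(F,F)$ has cohomology $\mathrm H_{-*}(\Omega P)$. In particular, $\mathrm H^*(R)$ vanishes in positive degrees and $\mathrm H^0(R)=\mathbf k[\pi_1(P)]$.

For a twisted complex $Y$ we may therefore regard
$$\mathcal H^j(Y)=\operatorname{Hom}^j_{\mathcal W}(F,Y)$$
as a local system on $P$. For $Y=P_E$ it is $E$, in degree $0$. The groups $\mathcal H^j(N)$ vanish for large $j$. We grade $N$ so that their top degree is $0$, and put
$$E_i=\mathcal H^{-i}(N).$$

If $\pi_1(L)$ is finite, then $\mathrm H_*(\Omega P)$ is finite-dimensional in each degree, so each $E_i$ has finite rank. If $L$ is a torus, then for a flat metric all chords from $F$ to $N$ have the same degree, so $E_i=0$ for $i>0$.

**Lemma 3.1.** *There is a constant $\nu$ with the following property. Let $Y$ be a twisted complex built from $N$ and objects $P_{E'}$, with $\mathcal H^j(Y)=0$ for $j>-m$. Then:*

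1. *For every local system $E$, we have $\operatorname{Hom}^i_{\mathcal W}(Y,P_E)=0$ for $i<m$, and $\operatorname{Hom}^m_{\mathcal W}(Y,P_E)=\operatorname{Hom}_{\pi_1(P)}(\mathcal H^{-m}(Y),E)$.*
2. *$\operatorname{Hom}^d_{\mathcal W}(N,Y)=0$ for $d>\nu-m$.*

*Proof.* Part (2) holds because $N$ is a finite twisted complex on $F$.

For (1), we claim that the Yoneda map
$$\operatorname{Hom}^*_{\mathcal W}(Y,P_E)\to\operatorname{Ext}^*_R(\mathrm{CW}^*(F,Y),E)$$
is an isomorphism. It suffices to check this for $Y=N$ and $Y=P_{E'}$. For $N$ and $P$ it follows from the Yoneda lemma.

For $P_{E'}$, note that a chord of $F$ projects to a based loop in $P$, and so acts on the fibre of $E'$. The formula
$$\psi(v,r_l,\dots,r_1)=\psi'(r_l,\dots,r_1)(v\,r_l\cdots r_1)$$
identifies $\hom_R(E',E)$ with $\hom_R(\mathbf k,\operatorname{Hom}_{\mathbf k}(E',E))$. The boundary of every disc is contractible in $T^*P$, so this identification respects the differentials and the Yoneda maps. It reduces the pair $(P_{E'},P_E)$ to the pair $(P,P_{\operatorname{Hom}(E',E)})$, proving the claim.

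Since $R$ has no cohomology in positive degrees, its derived category has the standard t-structure, whose heart consists of the $\mathrm H^0(R)$-modules. This gives (1). $\square$

### 3.2 Local and global curves

Write $U_r=\{|p|\le r\}\subset T^*P$ for a generic metric. After scaling the metric, we identify $U_2$ with a neighbourhood of $P$ in $Z$ in which $\Delta$ coincides with $N$. We call $U_2\setminus U_1$ the *shell*.

Fix $\sigma>0$ smaller than the length of every Reeb chord of $N$. Fix a function $H_{\rm out}$ on $Z\setminus U_1$ which equals $\sigma|p|$ on the shell, and whose chords from $\Delta$ to $\Delta$ are non-degenerate. A time-dependent Hamiltonian on $Z$ is *admissible* if it is

- negative on $P$;
- equal to $H_{\rm out}$ plus a constant outside $U_1$;
- non-degenerate for the pairs $(\Delta,\Delta)$ and $(\Delta,P)$.

An admissible Hamiltonian determines one on $T^*P$, of slope $\sigma$ outside $U_1$.

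On the shell, the Hamiltonian term in our equations will be either zero or $\sigma|p|\,d\beta$, where $\beta$ is a function on a strip equal to $0$ and $1$ on its two edges. We take the almost complex structure on the shell to be a fixed $J_0$, transported by the corresponding flow. Elsewhere it is generic. This suffices for transversality, since no non-constant curve or bubble lies entirely in the shell.

After undoing the flow, the part of a curve in the shell is $J_0$-holomorphic. Its boundary lies on $N$ and on a push-off of $N$, and these are disjoint there. The monotonicity lemma therefore gives a constant $\hbar\in(0,\frac12)$, depending only on the data in the shell, such that in both $Z$ and $T^*P$:
$$\text{a curve of energy less than }\hbar\text{ with an asymptote in }U_1\text{ lies in }U_2.\tag{3.1}$$

Give each chord in $U_1$ the degree and the action $\mathcal A$ that it has in $T^*P$. A curve $u$ in $Z$ with all asymptotes in $U_1$ defines a class in $\mathrm H_2(Z,U_1\cup\Delta)$. It is counted with weight $q^j$, where $2j$ is the Maslov index of this class.

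The area of the class, relative to the Liouville form, is $j$. Indeed, area and half the Maslov index agree in $\mathrm H^2(Z,P)$ and in $\mathrm H^2(Z,\Delta)$. They then agree in $\mathrm H^2(Z,U_1\cup\Delta)$ by Mayer–Vietoris, since $\mathrm H^1(Z,P\cap\Delta)=0$. So the geometric energy satisfies
$$0\le\mathsf E(u)\le j+\mathcal A(\text{output})-\sum\mathcal A(\text{inputs})+\kappa,\tag{3.2}$$
where $\kappa$ is the integral of the supremum norm of the curvature of the Hamiltonian term.

### 3.3 Lifting the Postnikov tower

Fix $m\ge1$ and put $\delta=\hbar/(10m)$. Choose Floer data for $(\Delta,P)$ and $(P,P)$, and consistent perturbation data, with Hamiltonian terms supported in $U_1$. Take these terms small enough that all chords have $|\mathcal A|<\delta$, and that $\kappa<\delta$ for polygons with at most $m$ inputs. See [BCS] for choices of this kind.

Consider a polygon with at most $m$ inputs and boundary labels $(\Delta,P,\dots,P)$ or $(P,\dots,P)$. By (3.2), its energy is at most $j+3m\delta<j+\hbar$. Hence $j\ge0$. By (3.1), the polygons with $j=0$ are exactly those counted in $T^*P$.

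These operations are therefore defined over $\mathbf k[q]$, and they reduce modulo $q$ to the operations of $\mathcal W$. We denote reduction modulo $q$ by a bar.

**Proposition 3.2.** *The local systems $E_0,\dots,E_{m-1}$ are unobstructed. There is a twisted complex $K_m$ over $\mathbf k[q]$, whose successive terms are $\Delta$ and shifts of $P_{E_0},\dots,P_{E_{m-1}}$, such that $\mathcal H^j(\bar K_m)=0$ for $j>-m$.*

*Proof.* Put $K_0=\Delta$. Suppose that for some $i<m$ we have constructed $K_i$, with $\mathcal H^j(\bar K_i)$ equal to $\mathcal H^j(N)$ for $j\le-i$ and zero otherwise.

On $\hom(K_i,P_{E_i})$ the Floer operator has the form
$$d=d_0+qd_1+q^2d_2+\cdots,\qquad\deg d_j=1-2j,$$
and it satisfies $d^2=\pm q\,\mathfrak m_0(E_i)$. By Lemma 3.1(1), the cohomology of $d_0$ vanishes in degrees below $i$, and in degree $i$ it is $\operatorname{End}_{\pi_1(P)}(E_i)$.

The equation $d_0d_1+d_1d_0=\pm\mathfrak m_0(E_i)$ shows that $\mathfrak m_0(E_i)$ acts as zero on this cohomology. Applying it to the identity of $E_i$ gives $\mathfrak m_0(E_i)=0$. Thus $E_i$ is unobstructed and $d^2=0$.

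Let $x_0$ be a $d_0$-cocycle representing the identity. We extend it to a $d$-cocycle $x=x_0+qx_1+\cdots$, one order at a time. The obstruction to choosing $x_j$ is a $d_0$-cohomology class of degree $i+1-2j<i$, so it vanishes. The process stops, because $x_j$ has degree $i-2j$ and the complex is bounded.

Let $K_{i+1}$ be the fibre of $x\colon K_i\to P_{E_i}[i]$. The map $x_0$ is an isomorphism on $\mathcal H^{-i}$, so the long exact sequence gives the inductive hypothesis for $i+1$. $\square$

Projection to the first term gives an exact triangle
$$K_m\to\Delta\to T_m,\tag{3.3}$$
where $T_m$ is a twisted complex on $P_{E_0},\dots,P_{E_{m-1}}$.

### 3.4 The action filtration

For admissible $H$, let $C(H)=\mathrm{CF}^*(\Delta,K_m;H)$. This is the sum of $\mathrm{CF}^*(\Delta,\Delta;H)$ and shifts of the groups $\mathrm{CF}^*(\Delta,P_{E_i};H)$. Its differential counts strips $\mathbb R\times[0,1]$ with lower edge on $\Delta$, and with punctures on the upper edge labelled by the twisting cochains of $K_m$.

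We reparametrise $H$ so that it acts only for $t<\frac12$, and we place the Hamiltonian terms belonging to the punctures in $t>\frac12$. The latter are small, are supported in $U_1$, and do not interact with $H$. So we can arrange $\kappa<\delta$ independently of $H$, with $\kappa=0$ when there are no punctures.

Add $2(i+1)\delta$ to all actions in the summand belonging to $E_i$. A strip with $l\ge1$ punctures loses at most $(l+1)\delta$ in (3.2), and gains at least $2l\delta$ from this shift. Consequently:

> $(\ast)$ Each term of the differential raises action by at least the energy of the strip plus the total power of $q$ in its twisting cochains.

The same holds for continuation maps of increasing homotopies, and for the chain homotopies between them. For $\alpha<\beta$ we can therefore define
$$\mathbb H^d_{[\alpha,\beta)}=\varinjlim_{H\text{ admissible}}\mathrm H^d\big(C(H)_{\ge\alpha}/C(H)_{\ge\beta}\big).$$
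These groups have long exact sequences for subdivision of the interval. The same construction in $T^*P$, with $\bar K_m$ in place of $K_m$, gives complexes $\bar C(H)$ over $\mathbf k$ and groups $\bar{\mathbb H}^d_{[\alpha,\beta)}$.

**Lemma 3.3.** *If $[\alpha,\beta)$ contains $(-\hbar/3,\hbar/3)$, then $\bar{\mathbb H}^d_{[\alpha,\beta)}=\operatorname{Hom}^d_{\mathcal W}(N,\bar K_m)$. If the two intervals are disjoint, then $\bar{\mathbb H}^d_{[\alpha,\beta)}=0$.*

*Proof.* The argument is a standard one; compare [CO]. The admissible Hamiltonians are cofinal among Hamiltonians on $T^*P$ that are negative on $P$ and have slope $\sigma$ at infinity. We first show that the limit is unchanged if we allow any slope $s\ge\sigma$ that is not a chord length.

Given $H$ of slope $s$, bend its graph at a large radius $r$ to obtain $H^r\le H$ of slope $\sigma$. A new chord of length $\ell<s$ has action at least $r(s-\ell)-O(1)$. For large $r$ this exceeds $\beta$. The continuation map from $H^r$ to $H$ is then an isomorphism on the window $[\alpha,\beta)$, since it is triangular with constant solutions on the diagonal. Every Hamiltonian of slope $\sigma$ below $H$ lies below $H^r$ for large $r$, so the two limits agree.

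The larger system has a cofinal family consisting of the functions $s|p|-\epsilon$, with $s\to\infty$ and $\epsilon\to0$, smoothed very close to $P$ and slightly perturbed. All their chords have action in $(-\delta,\delta)$. After the shifts, all generators of $\bar C(H)$ have action in $(-\hbar/3,\hbar/3)$. The limit of the full cohomology groups over this family is the wrapped group. $\square$

**Proposition 3.4.** *If $\alpha<\beta$ lie in $\mathbb Z+\frac12$ and $\beta\le(d+m-\nu)/2$, then $\mathbb H^d_{[\alpha,\beta)}=0$.*

*Proof.* First consider any window $[\alpha',\beta')$ of length less than $\hbar$. The chords of an admissible $H$ outside $U_1$ are those of $H_{\rm out}$. In each fixed degree their actions tend to infinity with $H$, so they can be ignored.

By $(\ast)$, a strip contributing within the window has energy less than $\hbar$, and it uses only the $q^0$-terms of the twisting cochains. By (3.1) it lies in $U_2$. The same holds for continuation maps, and in $T^*P$. Hence
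$$\mathbb H^d_{[\alpha',\beta')}=\bigoplus_{j\in\mathbb Z}q^j\,\bar{\mathbb H}^{d-2j}_{[\alpha'-j,\,\beta'-j)}.$$

Now divide $[\alpha,\beta)$ into the windows $[j-\hbar/3,j+\hbar/3)$ around its integers, and short windows between them. By Lemma 3.3 the latter contribute zero, while the window around $j$ contributes $\operatorname{Hom}^{d-2j}_{\mathcal W}(N,\bar K_m)$. Since $j<\beta$, we have $d-2j>\nu-m$. So this group vanishes too, by Lemma 3.1(2) and Proposition 3.2. $\square$

### 3.5 Computing the ideal

**Proposition 3.5.** *If $a\in\operatorname{Ann}(T_m)$ for every $m$, then $a\in I_L$.*

*Proof.* We may assume $a$ is homogeneous, of degree $d$. Fix $m$, and let $\beta$ be the largest element of $\mathbb Z+\frac12$ not exceeding $(d+m-\nu)/2$.

By (3.3), $a$ lifts to a class in $\operatorname{Hom}^d(\Delta,K_m)$. Represent this lift by a cocycle in some $C(H)$, and choose $\alpha\in\mathbb Z+\frac12$ below both its action and $\beta$. By Proposition 3.4, after continuation to a larger admissible $H'$, the cocycle is cohomologous to one of action at least $\beta$.

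Projection to $\mathrm{CF}^*(\Delta,\Delta;H')$ is a filtered chain map. So $a$ has a representative there of action at least $\beta$.

Since $H'$ is negative on $P$, there is a function $G$ on $X$ with $G|_L=0$ and $H'\le G\oplus G$. By (2.3),
$$c(a,2G)\ge\beta\ge(d+m-\nu)/2-1.$$
The constant $\nu$ does not depend on $m$, so $a\in I_L$. $\square$

**Proposition 3.6.** *We have $I_L\subset\operatorname{Ann}(T)$ for every twisted complex $T$ of unobstructed local systems on $P$.*

*Proof.* Take a homogeneous $a\in I_L$ and a homogeneous cocycle $\tau\in\hom(\Delta,T)$. There are functions $G$ vanishing near $L$ with $c(a,2G)$ arbitrarily large. Let $H$ be a small non-degenerate perturbation of $G\oplus G$.

Composition with $\tau$ is a chain map
$$\mathrm{CF}^*(\Delta,\Delta;H)\to\mathrm{CF}^*(\Delta,T;H),$$
which we define by punctured strips as in Section 3.4. Their curvature is bounded independently of $H$. So the map lowers action by at most a constant independent of $G$.

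Since $H$ is small near $P$, all chords in the target are short and lie near $\Delta\cap P$. In each degree, their actions are therefore bounded independently of $G$. A representative of $a$ of sufficiently large action must then map to zero, so $\tau\circ a=0$. $\square$

*Proof of Theorem A.* The two propositions give
$$I_L=\bigcap_m\operatorname{Ann}(T_m)=\bigcap_T\operatorname{Ann}(T).\tag{3.4}$$

If $\Delta_e$ is a summand of some $T$, then $e\operatorname{Ann}(T)=0$, so $eI_L=0$. Conversely, suppose $eI_L=0$. By finite-dimensionality, and by taking a direct sum, we find $\tau\colon\Delta\to T$ such that $a\mapsto\tau a$ is injective on $e\,\mathrm{QH}^*(X)$. By (2.5) there is $\tau'\colon T\to\Delta$ with $\int_X\tau'\tau a=\int_Xa$ for all $a\in e\,\mathrm{QH}^*(X)$. Then $\tau'\tau e=e$, so $\Delta_e$ is a summand of $T$. This proves (1).

If $\pi_1(L)$ is finite, the $E_i$ have finite rank. So (3.4) and Lemma 2.2 give $I_L=\ker\mathcal{CO}_L$.

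If $L$ is a torus, then $T_m=P_{E_0}$ for all $m$. So (3.4) and (2.4) give
$$I_L=\ker\mathcal{CO}^0_{\mathbf L}.\tag{3.5}$$
The irreducible local systems $\rho$ on $L$ have rank one, correspond to the maximal ideals of $S$, and define pairwise orthogonal objects. Thus $\mathcal{CO}_L$ is the product of the closed-open maps of the objects $(L,\rho)$.

When $\rho$ is a critical point of $W_L$, Smith [Sm1, Corollary H] identifies the map for $(L,\rho)$ with the completion of $\mathcal{CO}^0_{\mathbf L}$ at $\rho$. For other $\rho$ both targets vanish. The finitely generated $S$-module $\mathrm{HF}^*(L;S)$ embeds in the product of its completions, so $\ker\mathcal{CO}_L=\ker\mathcal{CO}^0_{\mathbf L}$. $\square$

## 4 Proof of Theorem B

By Lemma 2.1 and Theorem A, $L$ is $e$-heavy if and only if $e\cdot\operatorname{Hom}^*(\Delta,T)\ne0$ for some $T$. Multiplication by an idempotent preserves exact sequences. So this holds if and only if $e\cdot\mathrm{HF}^*(L;E)\ne0$ for some unobstructed $E$. By (2.4), that is equivalent to $\mathcal{CO}^0_{\mathbf L}(e)\ne0$.

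Now let $\pi_1(L)$ be virtually abelian. A local system $V$ as in the theorem gives such an $E$, namely $\operatorname{End}_{\mathbf k}(V)$.

Conversely, suppose $e\cdot\mathrm{HF}^*(L;S)\ne0$. Choose a normal subgroup $\mathbb Z^b\subset\pi_1(L)$ of finite index, and let $S_0$ be the ring of conjugation invariants in $\mathbf k[\mathbb Z^b]$. It is a finitely generated central subalgebra over which $S$ is a finite module. So $\mathrm{CF}^*(L;S)$ is a complex of finite $S_0$-modules.

Choose a maximal ideal $\mathfrak m\subset S_0$ at which $e\cdot\mathrm{HF}^*(L;S)$ has non-zero completion. By the Artin–Rees lemma this completion is $\varprojlim_j e\cdot\mathrm{HF}^*(L;S/\mathfrak m^jS)$, so one of these groups is non-zero.

The bimodule $S/\mathfrak m^jS$ is finite-dimensional. Its composition factors have the form $\operatorname{Hom}_{\mathbf k}(V,V')$ with $V$ and $V'$ irreducible. For one of them we must have $e\cdot\mathrm{HF}^*((L,V),(L,V'))\ne0$. This is a unital module over $e\cdot\mathrm{HF}^*((L,V),(L,V))$, so the latter is non-zero too. $\square$

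## 5 Proof of Theorem C

Conditions (1) and (2) are equivalent by Theorem A and Lemma 2.1. In the case of positive Ricci curvature, $\pi_1(L)$ is finite by Myers' theorem. Homogenising (2) gives (3), and (3) implies (4) by [EP2]. It remains to show that (4) implies (2).

### 5.1 Radial Hamiltonians

Call a Riemannian metric *unstable* if there is a $D>0$ such that every geodesic segment of length $D$ has positive index, with its endpoints fixed. The index and length of a closed geodesic then satisfy
$$\operatorname{ind}(\gamma)\ge\ell(\gamma)/D-1.\tag{5.1}$$
Metrics of positive Ricci curvature are unstable, by the proof of Myers' theorem. The next argument compares actions with indices, in the spirit of [EP2, Is].

**Proposition 5.1.** *If $L$ is a torus or admits an unstable metric, then (4) implies (2).*

*Proof.* Use a flat metric in the first case and an unstable one in the second. Choose $r>0$ such that $\{|p|\le2r\}$ lies in a Weinstein neighbourhood of $L$, with $r\le1/(2D)$ in the unstable case. Let $G=\max\{r-|p|,0\}$, extended by zero to $X$, and put
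$$\phi(s)=sr-c(e,sG)=-c(e,s(G-r)).$$
This function is continuous and non-decreasing. Any $H$ with $H|_L\ge0$ satisfies $H\ge s(G-r)-1$ for large $s$. So it suffices to show that $\phi$ is bounded above.

By (4), the complement of $\{|p|<r/2\}$ is not $e$-heavy. Some function that is non-positive there therefore has positive $\zeta_e$, and it lies below a multiple of $G$. Hence
$$c(e,sG)\to\infty\quad\text{as }s\to\infty.\tag{5.2}$$

We next list the possible values of $c(e,sG)$. Round off the two corners of $sG$ to obtain a smooth profile $g(|p|)$. Its orbits at radius $\rho$ correspond to closed geodesics $\gamma$, possibly constant, of length $-g'(\rho)$. In $T^*L$ such an orbit has action $g(\rho)+\rho\,\ell(\gamma)$. After a small perturbation, its degree differs from $\operatorname{ind}(\gamma)$ by an amount bounded in terms of $n$ [We].

To place the orbit in degree $0$ in $X$, we multiply by $q^{-j}$, where $2j$ is this degree. Now let the rounding shrink and use spectrality. We obtain a constant $C_0$ such that, for every $s$,
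$$c(e,sG)=sr-j\qquad\text{or}\qquad c(e,sG)=r\,\ell(\gamma)-j,\tag{5.3}$$
for some closed geodesic $\gamma$ and some integer $j$ with $|j-\frac12\operatorname{ind}(\gamma)|\le C_0$. The first alternative comes from the vertex and the linear part of the profile. The second comes from radius $r$ and beyond.

In the unstable case, (5.1) shows that values of the second type are at most $C_0+1$. By (5.2), the first alternative holds for all large $s$. Then $\phi$ is continuous and integer-valued for large $s$, so it is eventually constant.

In the flat case all indices vanish, so $|j|\le C_0$. Suppose $\phi(s_0)>C_0$. Then the second alternative holds for all $s\ge s_0$. Its values form a countable set independent of $s$, so $c(e,sG)$ is constant for $s\ge s_0$. This contradicts (5.2). $\square$

### 5.2 Constructing unstable metrics

Gromov [Gr] showed that in a closed simply connected manifold, homology classes of degree $j$ in the loop space are represented by loops of length $O(j)$. We need the following geometric counterpart.

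**Proposition 5.2.** *A closed connected manifold of dimension $n\ge2$ which has a Morse function without critical points of index $1$ admits an unstable metric.*

*Proof.* Let $f$ be such a function. Choose a metric $g$ for which the Hessian at each critical point has all eigenvalues equal to $1$ or $-n$. At a critical point of index $i\ge2$, the trace of the Hessian on any hyperplane is at most $(2-i)n-i\le-2$.

We can therefore choose $\epsilon>0$ with the following two properties:

- within distance $2\epsilon$ of a local minimum, $\nabla^2f$ is positive definite;
- within distance $2\epsilon$ of any other critical point, the trace of $\nabla^2f$ on every hyperplane is at most $-1$.

We claim that $\exp(2\Lambda f)\,g$ is unstable for large $\Lambda$. Below, norms and derivatives refer to $g$, and the positive constants $C_1,C_2,\dots$ do not depend on $\Lambda$.

Suppose this metric is not unstable. Taking a limit of longer and longer segments gives a complete geodesic all of whose segments have index zero. The unit tangent vectors to such geodesics form a compact flow-invariant set. So there is one, $\gamma$, along which $f$ attains its maximum at time $0$. Add a constant to $f$ so that this maximum is $0$, which only rescales the metric.

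Parametrise $\gamma$ by $g$-arclength $t$, with unit tangent $v$. The geodesic equation is $\nabla_vv=\Lambda(\nabla f)^\perp$. At $t=0$ we have $df(v)=0$, and so
$$0\ge(f\circ\gamma)''(0)=\nabla^2f(v,v)+\Lambda|\nabla f|^2.$$
Thus $|\nabla f(\gamma(0))|^2\le C_1/\Lambda$. For large $\Lambda$, the point $\gamma(0)$ lies within distance $\epsilon$ of a critical point. The same inequality shows that this critical point is not a minimum. Taylor's theorem also gives
$$\Lambda f(\gamma(t))\ge-C_2\qquad\text{for }|t|\le\Lambda^{-1/2}.\tag{5.4}$$

For a compactly supported normal field $\xi$, the second variation of the length $\int\exp(\Lambda f)\,dt$ is
$$Q(\xi)=\int\exp(\Lambda f)\Big(|\nabla_v^\perp\xi|^2-\langle \mathrm{Rm}(\xi,v)v,\xi\rangle+\Lambda\nabla^2f(\xi,\xi)-\Lambda^2df(\xi)^2\Big)dt.$$
Let $\xi_1,\dots,\xi_{n-1}$ be an orthonormal normal frame, parallel for $\nabla^\perp$. Let $\chi$ be a fixed bump function supported in $(-\epsilon,\epsilon)$ and equal to $1$ near $0$. Using $f\circ\gamma\le0$, the trace bound, and (5.4), we obtain
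$$\sum_iQ(\chi\xi_i)\le C_3-\Lambda\int\exp(\Lambda f)\chi^2\,dt\le C_3-2\exp(-C_2)\sqrt\Lambda.$$
This is negative for large $\Lambda$, contradicting the choice of $\gamma$. $\square$

### 5.3 Concluding the proofs

*End of the proof of Theorem C.* Only the simply connected case remains. A closed simply connected manifold of dimension at least $5$ has a Morse function without critical points of index $1$ [Mi, Theorem 8.1]. We stabilise to reach this range.

Let $l=2$ if $\operatorname{char}\mathbf k=2$, and $l=3$ otherwise. Let $L'$ be the diagonal in $X'=(\mathbb{CP}^l)^-\times\mathbb{CP}^l$. The ring $\mathrm{QH}^*(X')$ is a product of fields, and $\mathrm{HF}^*(L',L')\ne0$. So $L'$ is $e'$-heavy for the unit $e'$ of some field factor. By Lemma 2.1, $e'I_{L'}$ is a proper ideal of that field, hence zero, and $L'$ is $e'$-superheavy.

We use the product formula [EP2]
$$c(e\otimes e',G\oplus G')=c(e,G)+c(e',G').$$
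Let $O\times O'$ be a neighbourhood of $L\times L'$. By (4), there is a function $G$ with $G\le0$ outside $O$ and $\zeta_e(G)>0$. Choose $G'\le0$ which vanishes on $L'$ and is at most $-\max G$ outside $O'$. Then $\zeta_{e'}(G')\ge0$.

The function $G\oplus G'$ is non-positive outside $O\times O'$, and it has positive $\zeta_{e\otimes e'}$. Thus $L\times L'$ satisfies (4) for $e\otimes e'$. By Propositions 5.1 and 5.2 it satisfies (2). Applying this to the functions $H\oplus0$ gives (2) for $L$. $\square$

*Proof of Corollary D.* A rank-one local system on a torus has non-zero Floer cohomology exactly when it is a critical point of $W_L$ [BC]. So the first statement follows from Theorem B.

Suppose that $W_L$ has finitely many critical points. The first page of the Oh spectral sequence is then a Koszul resolution, so $\mathrm{HF}^*(L;S)=\operatorname{Jac}W_L$. Smith [Sm2] shows that $\mathcal{CO}^0_{\mathbf L}$ surjects onto the localisation of $\operatorname{Jac}W_L$ at its isolated critical points, which here is the whole ring. By (3.5) and Theorems A and C, $L$ is superheavy if and only if this surjection is injective. This is the stated equality of dimensions.

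It remains to show that a superheavy torus has finitely many critical points. By Theorem C, the closed-open map is injective for some finite set of local systems on $L$, and hence for every larger finite set. An injective closed-open map is an isomorphism [Ga2, Theorem 8]. Each critical point contributes a non-zero factor to the target, so there are at most $\dim\mathrm H^*(X;\mathbf k)$ of them. $\square$
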